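\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hch}{\widehat{\operatorname{ch}}_2}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}
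\newcommand{\pdeg}{\operatorname{pdeg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\db}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}

\title{Kobayashi--Hitchin Correspondence for Parabolic Higgs Sheaves on Normal K\"ahler Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove the nonabelian Hodge correspondence between tame harmonic bundles and polystable parabolic Higgs sheaves on a compact normal K\"ahler space with a reduced divisor, with no assumption on the singularities of either. The second Chern class that governs it is computed on a canonical parabolic extension to a resolution. This class is always independent of the Higgs field if and only if the pair is log canonical in codimension two.
\end{abstract}

\section{Introduction}
\subsection{Background}

On a compact K\"ahler manifold, the work of Donaldson, Uhlenbeck--Yau, Hitchin, Corlette and Simpson identifies semisimple local systems, harmonic bundles, and polystable Higgs bundles whose degree and second Chern number vanish; see \cite{Si88,Si92}. This correspondence has been extended in two directions.

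The first is to remove a divisor and record the growth of the metric along it by a parabolic structure. Simpson \cite{Si90} treated curves, Biquard \cite{Bq} smooth divisors, and Mochizuki \cite{Mo06,Mo07} simple normal crossing divisors in projective manifolds. On K\"ahler manifolds, Li \cite{Li} and Jiang--Li \cite{JL25} proved the Kobayashi--Hitchin correspondence for parabolic bundles and sheaves without Higgs field. The sequel \cite{JL26} treats the Bogomolov--Gieseker inequality and pluriharmonic metrics for parabolic Higgs sheaves. In all these works the pair is smooth with normal crossings.

The second direction, to which the introduction of \cite{JL25} points, is to let the base be singular. The correspondence on the regular locus is known for projective klt varieties, by Greb--Kebekus--Peternell--Taji \cite{GKPT}, and for compact K\"ahler klt spaces, by Zhang--Zhang--Zhang \cite{ZZZ}. Two properties of klt spaces are essential there. They have quotient singularities in codimension two, which provides orbifold Chern classes. They also have a quasi-\'etale cover on which all local systems of the regular locus extend. Both properties fail already for the cone over an elliptic curve.

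Without a Higgs field, more is known on general normal spaces. Chen \cite{Ch} proved the Donaldson--Uhlenbeck--Yau theorem there, together with a Bogomolov--Gieseker inequality formulated on resolutions. Wahl \cite{Wa} and Langer \cite{La00} defined second Chern classes for normal surfaces. Langer \cite{La26} has recently proved Wahl's main conjecture about them and extended the theory to normal varieties of higher dimension.

\subsection{Purpose}

We prove the correspondence for every pair. Throughout, $(X,\omega)$ is an irreducible compact normal K\"ahler space of dimension $n\ge2$, and $D$ is a reduced Weil divisor, possibly empty. We put $X^\circ=X_\reg\setminus D$.

The first difficulty is that no Chern class of the underlying sheaf can appear in the statement.

\begin{Example}\label{cone}
Let $X$ be the projective cone over a curve $C$ of genus $g\ge2$, polarized in degree $d$. Pull back to $X_\reg$ the uniformizing harmonic bundle $K_C^{1/2}\oplus K_C^{-1/2}$. Its reflexive extension to $X$ is a sum of two sheaves of rank one, each with Mumford self-intersection $(g-1)^2/d$. Any additive Chern character extending Mumford's theory therefore gives $c_1=0$ and $\ch_2=(g-1)^2/d>0$. For such a class, both the vanishing of Chern numbers of harmonic bundles and the Bogomolov--Gieseker inequality for Higgs sheaves are false.
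\end{Example}

We therefore attach a class to the sheaf together with its Higgs field. Let $\F$ be a tame parabolic Higgs sheaf on $(X,D)$, as defined in Section~\ref{s2}. It is a reflexive sheaf $F$ with filtrations along $D$ and a logarithmic Higgs field $\theta$; tameness means that the characteristic polynomial of $\theta$ is logarithmic on a resolution $\pi:Y\to X$. There are many extensions of $\F$ to a parabolic Higgs sheaf on $Y$. We call an extension \emph{balanced} if, on each exceptional divisor whose image has codimension two, its graded pieces are semistable parabolic Higgs sheaves of degree zero in the fibre direction (Definition~\ref{balanced}).

\begin{Theorem}[\textbf{Theorem} \ref{canonical}]\label{A}
On every resolution, $\F$ has a balanced extension $\G$. It is unique along the exceptional divisors whose image has codimension two. An extension is balanced if and only if it maximizes $\ch_2(\G)\cdot\pi^*\omega^{n-2}$. The class
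\[
\hch(\F):=\pi_*\ch_2(\G)\in H_{2n-4}(X,\R)
\]
depends neither on the resolution nor on $\omega$. It is rational if the weights of $\F$ are rational.
\end{Theorem}

A metric $h$ on a Higgs bundle is \emph{pluriharmonic} if the connection $\nabla_h+\theta+\theta^*$ is flat. It is \emph{adapted} to $\F$ if its growth at general points of $D$ defines the filtrations of $\F$. Our main result is the following.

\begin{Theorem}[\textbf{Theorem} \ref{KH}]\label{B}
For a tame parabolic Higgs sheaf $\F$ on $(X,D)$, the following are equivalent.
\begin{enumerate}
\item $\F$ is $\omega$-polystable, $\deg_\omega\F=0$ and $\hch(\F)\cdot\omega^{n-2}=0$.
\item $F$ is locally free on $X^\circ$ and has an adapted pluriharmonic metric there.
\end{enumerate}
The metric is unique up to automorphisms of $\F$. Every harmonic bundle on $X^\circ$ which is tame at general points of $D$ arises in this way from a unique $\F$.
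\end{Theorem}

\begin{Corollary}[\textbf{Corollary} \ref{locsys}]
The category of semisimple local systems on $X_\reg$ is equivalent to the category of tame polystable reflexive Higgs sheaves on $X$ with $\deg_\omega=0$ and $\hch\cdot\omega^{n-2}=0$.
\end{Corollary}

Write $\widehat\Delta(\F)=\pi_*\bigl(c_1(\G)^2-2r\ch_2(\G)\bigr)$, where $r$ is the rank and $\G$ is balanced.

\begin{Corollary}[\textbf{Corollary} \ref{BG}]
If $\F$ is $\omega$-semistable, then $\widehat\Delta(\F)\cdot\omega^{n-2}\ge0$.
\end{Corollary}

The last theorem says exactly when the phenomenon of Example~\ref{cone} occurs. Let $\F_0$ denote $\F$ with the zero Higgs field.

\begin{Theorem}[\textbf{Theorem} \ref{lc}]\label{C}
The equality $\hch(\F)=\hch(\F_0)$ holds for all tame $\F$ if and only if $(X,D)$ is log canonical in codimension two.
\end{Theorem}

So for dlt and log canonical pairs, Theorem~\ref{B} involves only a Chern class of the parabolic sheaf. For klt spaces this is the orbifold Chern class (Remark~\ref{klt}). We treat only polystable objects and semisimple local systems; in the klt case, \cite{ZZZ} also treats their extensions.

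Theorem~\ref{B} does not follow by applying the normal crossing theory on $Y$. The filtrations along the exceptional divisors must first be found. Even then, $\pi^*\omega$ is not a K\"ahler class, and condition (1) says nothing about the divisors lying over subsets of codimension at least three. Thus we are not given a sheaf on $Y$ whose Chern numbers vanish for a K\"ahler class.

Several ideas come from earlier work. Improving an extension by modifications along a divisor goes back to Langton, and Chen--Sun \cite{CS} found optimal extensions for the blow-up of a smooth point. The perturbation of weights, and the control of a limiting metric on transverse discs, are taken from Mochizuki \cite{Mo06}. We claim no novelty for the existence of a second Chern class when $\theta=0$ and $D=\emptyset$. The proofs do not use \cite{JL26} or \cite{La26}.

\subsection{Outline of the paper}
\begin{itemize}
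\item \S\ref{s2}: We define parabolic Higgs sheaves on $(X,D)$ and their extensions to a resolution.
\item \S\ref{s3}: We construct Hermitian--Einstein metrics on small perturbations of an extension. They bound $\ch_2$ from above on the set of all extensions.
\item \S\ref{s4}: We show that the upper bound is attained, and that the maximizer is balanced and unique.
\item \S\ref{s5}: We prove the correspondence.
\item \S\ref{s6}: We determine when $\hch$ depends on the Higgs field.
\end{itemize}

\section{Elementary notions on parabolic Higgs sheaves}\label{s2}

We often use that a plurisubharmonic (psh) function on a normal space extends across analytic subsets of codimension two \cite{GR}. In particular, a psh function defined on $X$ outside such a subset is constant.

\subsection{Resolutions}

A \emph{resolution} of $(X,D)$ is a projective bimeromorphic map $\pi:Y\to X$ from a manifold with the following properties. The exceptional locus is a divisor $E=\bigcup E_i$. The sum $B$ of $E$ and the strict transform of $D$ has simple normal crossings. There is an effective divisor $A$ supported on $E$ such that $-A$ is $\pi$-ample. By Hironaka's theorem resolutions exist, and any two are dominated by a third. We write $B_i$ for the components of $B$.

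Put $\alpha=\pi^*\omega$. Then $E_i\cdot\alpha^{n-1}=0$, and the class $\alpha-\delta A$ is K\"ahler for small $\delta>0$. Letting $\delta\to0$ in the Hodge index theorem gives
\begin{equation}\label{hodge}
\gamma^2\cdot\alpha^{n-2}\le(\gamma\cdot\alpha^{n-1})^2/\alpha^n\qquad(\gamma\in H^{1,1}(Y,\R)).
\end{equation}

A \emph{centre} is a subvariety $Z=\pi(E_i)$ of dimension $n-2$. We put $I_Z=\{i:\pi(E_i)=Z\}$. For $i\in I_Z$ and a coherent sheaf $Q$ on $E_i$, let $\deg_ZQ$ be the degree of $Q$ on a general fibre of $E_i\to Z$. Then $c_1(Q)$ pushes forward to $\deg_Z(Q)[Z]$. Put $(E_i\cdot E_j)_Z=\deg_Z\cO(E_j)|_{E_i}$. This symmetric matrix, indexed by $I_Z$, has nonnegative entries off the diagonal, and $(A\cdot E_i)_Z<0$ for all $i$. Hence it is negative definite.

A class in $H_{2n-4}(X,\R)$ is determined by its restriction to the complement of an analytic subset of codimension three. We discard such subsets freely when computing these classes.

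\subsection{Parabolic Higgs sheaves}

A \emph{parabolic sheaf} on $(X,D)$ is a reflexive sheaf $F$ together with, for each component $D_j$, reflexive subsheaves ${}^jF_c\subset F(*D_j)$, $c\in\R$. They are decreasing and left continuous in $c$, and satisfy ${}^jF_0=F$ and ${}^jF_{c+1}={}^jF_c(-D_j)$. The quotients $\Gr^j_c={}^jF_c/{}^jF_{>c}$ are torsion-free sheaves on $D_j$. They are required to vanish for all but finitely many $c$ modulo $\Z$, the \emph{weights}. By reflexivity, everything is determined in codimension one. For a normal crossing pair these are the saturated reflexive parabolic sheaves of \cite{Mo06,JL25}.

A \emph{Higgs field} is a map $\theta:F\to F\otimes\Omega^1$ on $X^\circ$ with $\theta\wedge\theta=0$, which sends ${}^jF_c$ into ${}^jF_c\otimes\Omega^1(\log D)$ at general points of $D_j$. We write $\F$ for the whole datum and $r$ for its rank. Morphisms commute with the Higgs fields and preserve the filtrations. The degree is
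\[
\deg_\omega\F=\Bigl(c_1(F)+\sum_j\sum_{c\in[0,1)}c\,\rk(\Gr^j_c)\,D_j\Bigr)\cdot\omega^{n-1}.
\]
Stability, semistability and polystability refer to the slopes of saturated $\theta$-invariant subsheaves with the induced filtrations. A metric $h$ on $F|_{X^\circ}$ is \emph{adapted} if, near a general point of $D_j=\{z=0\}$, the sheaf ${}^jF_c$ consists of the holomorphic sections on $X^\circ$ with $|s|_h=O(|z|^{c-\epsilon})$ for all $\epsilon>0$.

\begin{Definition}
A Higgs field is \emph{tame} if the coefficients of its characteristic polynomial extend to sections of the symmetric powers of $\Omega^1_Y(\log B)$. An \emph{extension} of $\F$ is a parabolic Higgs sheaf $\G$ on $(Y,B)$ which is identified with $\F$ on $Y\setminus E$.
\end{Definition}

Tameness does not depend on $Y$, and it holds if and only if an extension exists. Indeed, if $\theta$ is tame, the commuting endomorphisms $\theta(v)$, for $v$ a logarithmic vector field, are integral over $\cO_Y$. They therefore generate from $(\pi^*F)^{**}$ a coherent invariant sheaf. Its reflexive hull, with zero weights along $E$, is an extension. The converse is clear.

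The direct images of two extensions have the same reflexive hull $F$. So two extensions differ meromorphically along $E$, and the filtrations along different $E_i$ can be chosen independently.

\begin{Lemma}\label{tame}
A harmonic bundle on $X^\circ$ whose characteristic polynomial is logarithmic at general points of $D$ is tame. In particular every harmonic bundle on $X_\reg$ is tame.
\end{Lemma}
\begin{proof}
The eigenvalues of $\theta$ are closed $1$-forms. To see this, let $p$ be the projection onto a generalized eigenspace at a general point. Then $d\tr(p\theta)=\tr(\partial_hp\wedge\theta)+\tr(p\,\partial_h\theta)=0$, because $\partial_hp$ is off-diagonal and $\partial_h\theta=0$.

Since $X$ is normal, the coefficients of the characteristic polynomial are meromorphic on $Y$. So there is a generically finite projective map $Y'\to Y$ from a manifold on which each eigenvalue becomes a closed meromorphic form $\eta$ with normal crossing poles. Let $Y'\to X'\to X$ be the Stein factorization. By hypothesis, $\eta$ has multiple poles only along divisors contracted by $Y'\to X'$.

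Locally $\eta=\sum c_i\,dz_i/z_i+du$, where $u$ is meromorphic and well defined modulo holomorphic functions. The polar divisor $P$ of $u$ is thus globally defined and exceptional. The leading part of $u$ is a nonzero section of $\cO(P)$ on every component of $P$. If $P\ne0$, the negativity lemma gives a component covered by curves on which $P$ has negative degree, a contradiction. Hence $\eta$ is logarithmic, and $\theta$ is tame.
\end{proof}

The next lemma is a form of Grothendieck's boundedness lemma; compare \cite[\S7]{JL25}.

\begin{Lemma}\label{gap}
The degrees of saturated subsheaves of $\F$ take only finitely many values above any given number.
\end{Lemma}
\begin{proof}
The weights contribute finitely many values. We may choose $Y$ so that $V=\pi^*F/\text{torsion}$ is locally free, and consider $c_1(S)\cdot\alpha^{n-1}$ for saturated $S\subset V$. Let $\kappa$ be a K\"ahler form in the class $\alpha-\delta A$. By the Gauss--Codazzi formula, $C\kappa-c_1(S)$ contains a closed positive current $T$, with $C$ independent of $S$.

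Write $T=T'+\sum t_i[E_i]$, where $T'$ has generic Lelong number zero along each $E_i$. The class of $T'$ is pseudoeffective on each $E_i$ \cite[Proposition 2.4]{Bo}. Since $\alpha^{n-1}-\kappa^{n-1}=\delta A\cdot\sum_j\alpha^j\kappa^{n-2-j}$ in cohomology,
\[
T'\cdot\kappa^{n-1}\le T'\cdot\alpha^{n-1}=(C\kappa-c_1(S))\cdot\alpha^{n-1}.
\]
A lower bound on the degree therefore confines $c_1(S)$ to a bounded subset of $H^2(Y,\R)/\sum\R[E_i]$. The integral classes are discrete in this quotient, and the degree factors through it.
\end{proof}

It follows as usual that Harder--Narasimhan and Jordan--H\"older filtrations exist. Also, if $\F$ is stable, the slopes of its proper invariant subsheaves stay a fixed distance below the slope of $\F$.

\subsection{Parabolic Chern character}

Let $\G$ be a parabolic sheaf on $(Y,B)$ with underlying sheaf $V$, and put $r^i_c=\rk\Gr^i_c$. At a general point of a component $P$ of $B_i\cap B_j$, the two flags on $V$ have bigraded pieces of ranks $r^P_{c,c'}$. With all weights taken in $[0,1)$,
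\begin{align}
c_1(\G)&=c_1(V)+\sum_{i,c}c\,r^i_c[B_i],\notag\\
\ch_2(\G)&=\ch_2(V)+\sum_{i,c}\Bigl(c\,\iota_{i*}c_1(\Gr^i_c)+\frac{c^2}2r^i_c[B_i]^2\Bigr)+\sum_P\sum_{c,c'}cc'\,r^P_{c,c'}[P],\label{ch2}
\end{align}
where $\iota_i$ is the inclusion of $B_i$. We put $\Delta(\G)=c_1(\G)^2-2r\ch_2(\G)$. We use the following facts from \cite[Chapter 3]{Mo06}, \cite{IS} and \cite[\S2]{JL25}.
\begin{enumerate}
\item[(C1)] On each component, $[0,1)$ may be replaced by any interval $[c,c+1)$, if $V$ is replaced by the corresponding member of the filtration. For fixed flags the classes are continuous in the weights, also when weights collide modulo $\Z$.
\item[(C2)] If $\G$ is filtered by saturated subsheaves and $\G_l$ are the reflexive hulls of the quotients, then $c_1(\G)=\sum c_1(\G_l)$, and $\sum\ch_2(\G_l)-\ch_2(\G)$ is the class of an effective real cycle.
\item[(C3)] Outside codimension three, $\G$ is locally a direct sum of parabolic line bundles. There it can be pulled back by maps of normal crossing pairs, compatibly with $c_1$ and $\ch_2$.
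\item[(C4)] Parabolic sheaves with weights in $\frac1N\Z$ are the same as reflexive orbi-sheaves on the orbifold $Y_N$ of $N$-th roots of the $B_i$, with the same $c_1$ and $\ch_2$. A local section $e$ of weight $c$ along $z=0$ gives the generator $z^{-c}e$.
\end{enumerate}
Continuity and (C2) are read off from the Iyer--Simpson formula, which expresses the Chern character as a weighted average of those of the sheaves $\bigcap_i{}^iV_{c_i}$.

If $\G$ is an extension of $\F$, then $c_1(\G)\cdot\alpha^{n-1}=\deg_\omega\F$, and the same holds for corresponding saturated subsheaves.

\section{Hermitian--Einstein metrics on perturbed extensions}\label{s3}

Fix a resolution and an extension $\G$ of $\F$. Let $U\subset Y\setminus B$ be the locus where $F$ is locally free. For a metric $h$ on $F|_U$, let
\[
R(h)=F_h+[\theta,\theta^*]+\partial_h\theta+\db\theta^*
\]
be the curvature of $\nabla_h+\theta+\theta^*$, and $R(h)^\perp$ its trace-free part.

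\subsection{Model metrics}

The residue of $\theta$ acts on $\Gr^i_c$ with constant eigenvalues, since $B_i$ is compact. The kernels of the powers of its nilpotent part are saturated and $\theta$-invariant. Refine the filtrations of $\G$ by these kernels. A \emph{perturbation} $\G'$ of $\G$ is obtained by giving the steps of the refined filtrations distinct rational weights, in the same order and close to the original ones. The residues act semisimply on the graded pieces of $\G'$. The weights along $D$ move too, so $\G'$ is an extension of a perturbation $\F'$ of $\F$. By Lemma~\ref{gap}, if $\F$ is stable, so is $\F'$ for small perturbations.

\begin{Lemma}\label{model}
Given $\G'$, there are a compact K\"ahler orbifold $(\cY,\kappa)$ over $Y$, containing $U$ as the complement of a normal crossing divisor, an orbi-bundle $\cV$ on $\cY$ extending $F|_U$, and a smooth metric $K$ on $\cV$, with the following properties.
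\begin{enumerate}
\item $c_1$, $c_1^2$ and $\ch_2$ of $\cV$ and of $\G'$ have the same products with powers of $\alpha$.
\item $R(K)$ extends smoothly to $\cY$, and $\tr R(K)=\tr F_K$. For every K\"ahler form $\omega'$ on $\cY$,
\[
\int\tr\bigl(R(K)\wedge R(K)\bigr)\wedge\omega'^{n-2}=-8\pi^2\ch_2(\cV)\cdot\omega'^{n-2}.
\]
\item If $\G''$ is another perturbation, with weights at least those of $\G'$, its metric $K''$ satisfies $K''\le CK$ on $U$ for some $C$.
\end{enumerate}
\end{Lemma}
\begin{proof}
View $\G'$ as a reflexive sheaf on the K\"ahler orbifold $Y_N$. Its restriction to a boundary component is the direct sum of the graded pieces, so the residue is semisimple on it. By functorial flattening and resolution (see \cite[\S2.1]{ZZZ}), there is a projective modification $\cY\to Y_N$, isomorphic over $U$, such that the pullback $\cV$ of $\G'$ modulo torsion is locally free and the complement of $U$ has simple normal crossings. Since $\G'$ is locally free outside codimension three, (1) holds.

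Property (3) holds for any smooth metrics. Local generators of $\G'$ are sections of $\G''$, so they are bounded for $K''$. Every $K$-unit vector is a combination of these generators with bounded coefficients.

The Higgs field on $\cV$ is logarithmic. Its residue along a boundary divisor of $\cY$ is $\sum m_iR_i$, where the $R_i$ are the residues on $Y_N$ and $m_i$ is the multiplicity of that divisor in the pullback of the $i$-th component. The $R_i$ commute, and those with $m_i>0$ are semisimple along the divisor. So all residues on $\cY$ are semisimple.

Near each boundary component, the spectral projections of the residue extend uniquely to idempotents in the commutative algebra generated by $\theta$. They give a holomorphic $\theta$-invariant decomposition of $\cV$. The decompositions for different components are compatible. By a partition of unity, choose $K$ so that each is orthogonal near its component.

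In a chart with boundary $w_1\cdots w_l=0$, the Higgs bundle $\cV$ is now an orthogonal direct sum. On each summand $\theta-\sum c_i\,dw_i/w_i$ is holomorphic, for some constants $c_i$. Closed scalar forms do not contribute to $R(K)$, so $R(K)$ is smooth. The logarithmic form $\tr\theta$ is closed, so $\tr R(K)=\tr F_K$.

Finally, $\tr([\theta,\theta^*]^2)=0$ because $\theta\wedge\theta=0$. The $(2,2)$-part of $\tr R(K)^2-\tr F_K^2$ is then $2\db\tr(\partial_K\theta\wedge\theta^*)$. The form $\partial_K\theta$ is smooth, and the only singular terms in $\theta^*$ are multiples of $d\bar w_i/\bar w_i=\db\log|w_i|^2$, which is $\db$-closed as a current. So Stokes' theorem produces no boundary term, and (2) follows.
\end{proof}

\subsection{Hermitian--Einstein metrics}

Let $\omega'$ be a K\"ahler form on $\cY$. Then $(U,\omega')$ satisfies Assumptions 1--3 of \cite{Si88}, as in Proposition 2.2 there. If $\sigma$ is the canonical section of the boundary divisor, $-\log|\sigma|^2$ is an exhaustion function with bounded $\partial\db$. In this situation Simpson's theorem reads as follows.

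\begin{Theorem}[{\cite[Theorem 1 and Proposition 3.5]{Si88}}]\label{simpson}
Suppose that $R(K)$ is bounded and that $(F|_U,\theta,K)$ is analytically stable, meaning stable for the degrees defined by the Chern--Weil integrals of $K$. Then there is a metric $h$, mutually bounded with $K$, such that $\det h=\det K$, $\Lambda R(h)^\perp=0$ and
\[
\int_U\tr R(h)^2\wedge\omega'^{n-2}\le\int_U\tr R(K)^2\wedge\omega'^{n-2}.
\]
\end{Theorem}

\begin{Proposition}\label{HE}
Suppose that $\F'$ is stable, and put $\omega_\epsilon=\alpha+\epsilon\kappa$. For all small $\epsilon>0$ there is a metric $h$ on $F|_U$, mutually bounded with $K$, such that $\sqrt{-1}\Lambda R(h)=\lambda\,\id$ and
\begin{align}
\int_U|R(h)^\perp|^2\frac{\omega_\epsilon^n}{n!}&\le\frac{4\pi^2}r\,\Delta(\cV)\cdot\frac{\omega_\epsilon^{n-2}}{(n-2)!},\label{en1}\\
\int_U\bigl(|R(h)|^2-r\lambda^2\bigr)\frac{\omega_\epsilon^n}{n!}&\le-8\pi^2\ch_2(\cV)\cdot\frac{\omega_\epsilon^{n-2}}{(n-2)!}.\label{en2}
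\end{align}
Here $\lambda=2\pi n\,c_1(\cV)\cdot\omega_\epsilon^{n-1}/(r\,\omega_\epsilon^n)$.
\end{Proposition}
\begin{proof}
By the Gauss--Codazzi formula, the numbers $c_1(S)\cdot\alpha^j\kappa^{n-1-j}$ are bounded above for saturated $S\subset\cV$. So the $\omega_\epsilon$-slope of $S$ exceeds its $\alpha$-slope by at most $C\epsilon$. By Lemma~\ref{gap}, $(\cV,\theta)$ is $\omega_\epsilon$-stable for small $\epsilon$.

Let $S$ be a saturated invariant subsheaf on $U$ of finite analytic degree. Its orthogonal projection is bounded and has $L^2$ derivative, so in each chart of $\cY$ it is a weakly holomorphic subbundle. By \cite{UY} it comes from a coherent subsheaf of $\cV$, and its analytic degree is the degree of that subsheaf. Hence analytic stability holds.

Multiply $K$ by a smooth function to make $\Lambda\tr F_K$ constant, and apply Theorem~\ref{simpson}. The two inequalities follow from Lemma~\ref{model}(2) and the pointwise identity
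\[
\tr(R\wedge R)\wedge\frac{\omega_\epsilon^{n-2}}{(n-2)!}=\bigl(|R|^2-|\Lambda R|^2\bigr)\frac{\omega_\epsilon^n}{n!},
\]
applied to $R(h)^\perp$ and to $R(h)$.
\end{proof}

\begin{Proposition}\label{upper}
The numbers $\ch_2(\G)\cdot\alpha^{n-2}$ are bounded above as $\G$ runs over the extensions of $\F$. If $\F$ is semistable, every extension satisfies
\[
\Delta(\G)\cdot\alpha^{n-2}\ge0,\qquad 2r\ch_2(\G)\cdot\alpha^{n-2}\le(\deg_\omega\F)^2/\alpha^n.
\]
\end{Proposition}
\begin{proof}
If $\F$ is stable, let $\epsilon\to0$ in \eqref{en1} and then let $\G'$ tend to $\G$. This gives $\Delta(\G)\cdot\alpha^{n-2}\ge0$.

In general, fix a filtration of $\F$ by saturated invariant subsheaves with stable quotients. Let $\F_l$ be their reflexive hulls, of ranks $r_l$. An extension $\G$ induces extensions $\G_l$ of the $\F_l$. By (C2), the stable case and \eqref{hodge},
\[
2\ch_2(\G)\cdot\alpha^{n-2}\le\sum_l\frac{c_1(\G_l)^2\cdot\alpha^{n-2}}{r_l}\le\sum_l\frac{(\deg_\omega\F_l)^2}{r_l\,\alpha^n}.
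\]
The right side does not depend on $\G$.

If $\F$ is semistable, take all the $\F_l$ of the same slope. Then $\gamma_l=c_1(\G_l)/r_l-c_1(\G)/r$ satisfies $\gamma_l\cdot\alpha^{n-1}=0$. The first inequality above gives $\Delta(\G)\cdot\alpha^{n-2}\ge-r\sum r_l\gamma_l^2\cdot\alpha^{n-2}\ge0$. The last assertion follows from \eqref{hodge}.
\end{proof}

\section{The canonical extension}\label{s4}

\subsection{Balanced extensions}

Let $\G$ be an extension, $Z$ a centre and $i\in I_Z$. Consider the components $P$ of the intersections $E_i\cap B_j$ with $\pi(P)=Z$, and let $m_P$ be the degree of $P\to Z$. The flag along $B_j$ makes $\Gr^i_a$ a parabolic sheaf along $P$. For a saturated subsheaf $S\subset\Gr^i_a$, let $\mathrm{wt}_P(S)$ be the sum of the weights in $[0,1)$ induced on $S$ along $P$, counted with multiplicity. Put
\[
\pdeg S=\deg_ZS+a\rk(S)\,(E_i\cdot E_i)_Z+\sum_Pm_P\,\mathrm{wt}_P(S).
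\]
This is the parabolic degree of $S$ on a general fibre of $E_i\to Z$, corrected by the normal bundle. It is unchanged by $a\mapsto a+1$. The logarithmic vector fields of $(Y,B)$ act on $\Gr^i_a$ through $\theta$, so we may speak of invariant subsheaves.

\begin{Definition}\label{balanced}
$\G$ is \emph{balanced over $Z$} if, for all $i\in I_Z$ and all $a$, we have $\pdeg\Gr^i_a=0$ and $\pdeg S\le0$ for every saturated invariant $S\subset\Gr^i_a$. It is \emph{balanced} if this holds for every centre.
\end{Definition}

This condition does not involve $\omega$. The condition over $Z$ involves no exceptional divisors other than the $E_i$, $i\in I_Z$.

\begin{Lemma}\label{maxprinciple}
Let $\G_1,\G_2$ be extensions of $\F_1,\F_2$ which are balanced over $Z$. Then every morphism $f:\F_1\to\F_2$ preserves the filtrations along $E_i$ for $i\in I_Z$.
\end{Lemma}
\begin{proof}
Assume $f\ne0$. For each exceptional $E_i$, let $p_i$ be the least real number such that $f$ lowers the filtration along $E_i$ by at most $p_i$. Put $M=\sum p_iE_i$, and let $\G_2(M)$ be $\G_2$ with its weights along $E_i$ raised by $p_i$. Then $f:\G_1\to\G_2(M)$ is a morphism. Passing from $\G_2$ to $\G_2(M)$ adds $\rk(S)(M\cdot E_i)_Z$ to $\pdeg S$.

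Fix $i\in I_Z$. By minimality of $p_i$, the map $f$ induces a nonzero map $\Gr^i_a\G_1\to\Gr^i_a\G_2(M)$ for some $a$. It respects the Higgs fields and the flags along the $P$. Its image has $\pdeg\ge0$ as a quotient of the source. Saturating it in the target and taking the induced weights can only increase $\pdeg$. Since $\G_2$ is balanced, we get $(M\cdot E_i)_Z\ge0$.

Write $\sum_{i\in I_Z}p_iE_i=M^+-M^-$, with $M^\pm$ effective and without common components. Then $(M^+\cdot M^+)_Z\ge(M^+\cdot M^-)_Z\ge0$. Negative definiteness gives $M^+=0$.
\end{proof}

\subsection{Maximizing the second Chern character}

Fix an extension $\G^0$, with underlying sheaf $V^0$. For any other extension $\G$, formula \eqref{ch2} gives
\[
\pi_*\bigl(\ch_2(\G)-\ch_2(\G^0)\bigr)=\sum_Ze_Z(\G)[Z],
\]
where, up to an additive constant,
\begin{equation}\label{energy}
e_Z(\G)=\frac\nu2+\sum_{j,b}b\,d^j_b+\sum_{i\in I_Z}\sum_a\Bigl(a\,d^i_a+\frac{a^2}2r^i_a(E_i\cdot E_i)_Z\Bigr)+\sum_{\pi(P)=Z}m_P\sum_{c,c'}cc'r^P_{c,c'}.
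\end{equation}
Here $b$ runs over the fixed weights along the strict transform of $D_j$, and $a$ over the weights along $E_i$. The remaining symbols are the following integers.
\begin{itemize}
\item $d^i_a=\deg_Z\Gr^i_a$.
\item $d^j_b$ is the coefficient of $Z$ in the direct image of $c_1(\Gr^j_b\G)-c_1(\Gr^j_b\G^0)$, which is a divisor supported on the intersection with $E$.
\item $\nu/2$ is the coefficient of $Z$ in $\pi_*(\ch_2V-\ch_2V^0)$. To see that $\nu$ is an integer, compare $V$ and $V^0$ with a common subsheaf, filter the quotients by sheaves $Q$ on the $E_i$, and use $\ch_2(\iota_{i*}Q)=\iota_{i*}c_1(Q)-\frac12\rk(Q)[E_i]^2$.
\end{itemize}
All these numbers are computed over a general point of $Z$. So $e_Z(\G)$ depends only on the filtrations along $E_i$, $i\in I_Z$.

Keep the flags fixed and vary the weights $a$. By (C1), $e_Z$ is given by the quadratic polynomial \eqref{energy} as long as no two weights on the same $E_i$ collide modulo $\Z$. Its derivative with respect to the weight of $\Gr^i_a$ is $\pdeg\Gr^i_a$.

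Its quadratic part is negative definite. Indeed, for a variation $x=(x^i_a)$ put $|x^i|^2=\sum_ar^i_a(x^i_a)^2$. If $P\subset E_i\cap E_j$, then $\sum_{a'}r^P_{a,a'}=r^i_a$, so the Cauchy--Schwarz inequality gives $\sum r^P_{a,a'}x^i_ax^j_{a'}\le|x^i||x^j|$. The quadratic part is therefore at most
\[
\frac12\sum_{i,j\in I_Z}(E_i\cdot E_j)_Z\,|x^i||x^j|,
\]
which is negative for $x\ne0$.

\begin{Proposition}\label{maximum}
The function $e_Z$ attains its maximum, and every maximizer is balanced over $Z$.
\end{Proposition}
\begin{proof}
We may restrict to extensions that agree with $\G^0$ along the $E_i$ with $i\notin I_Z$. For these, $\ch_2(\G)\cdot\alpha^{n-2}$ is a constant plus $e_Z(\G)\int_Z\omega^{n-2}$. So $e_Z$ is bounded above by Proposition~\ref{upper}.

Call $\G$ \emph{critical} if $\pdeg\Gr^i_a=0$ for all $i\in I_Z$ and all $a$. Starting from any $\G$, move the weights along the segment towards the maximum point of the polynomial \eqref{energy}. Then $e_Z$ increases. Either we reach a critical extension, or two weights collide. In the second case we start again with fewer weights, using the continuity in (C1). So every value of $e_Z$ is at most its value at some critical extension.

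It now suffices to show that $e_Z$ takes finitely many nonnegative values on critical extensions. We write these with weights in $[0,1)$ and bound each term of \eqref{energy}.

The ranks $r^i_a$ and $r^P_{c,c'}$ have finitely many possibilities. The equations $\pdeg\Gr^i_a=0$ bound the integers $d^i_a$. Given the ranks and the $d^i_a$, the same equations determine the weights $a$, because the quadratic part is nondegenerate.

To bound $d^j_b$, fix a small $\delta>0$. Replace the weight $b$ by $b\pm\delta$, in both $\F$ and $\G$. By \eqref{ch2}, this changes $\ch_2(\G)\cdot\alpha^{n-2}$ by
\[
\pm\delta\,d^j_b\int_Z\omega^{n-2}+O(1),
\]
where the error is bounded independently of $\G$. Proposition~\ref{upper}, applied to the two modified sheaves on $X$, bounds the resulting numbers from above. Since $e_Z(\G)\ge0$, the integer $d^j_b$ is bounded on both sides.

Finally $\nu$ is bounded, because $e_Z(\G)$ and all the other terms are. So there are finitely many values, and the maximum is attained.

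A maximizer is critical. Let $S\subset\Gr^i_a$ be saturated and invariant. Insert $S$ into the filtration along $E_i$ and give it the weight $a+t$, with $t>0$ small. This is again an extension, and the derivative of $e_Z$ at $t=0$ is $\pdeg S$. Hence $\pdeg S\le0$.
\end{proof}

\begin{Theorem}\label{canonical}
Theorem~\ref{A} holds. More precisely, if $\G$ is balanced and $\G'$ is any extension, then $e_Z(\G')\le e_Z(\G)$ for each centre $Z$, with equality if and only if $\G'$ and $\G$ agree along the $E_i$, $i\in I_Z$.
\end{Theorem}
\begin{proof}
Combining maximizers for the different centres gives a balanced extension. By Lemma~\ref{maxprinciple}, applied to the identity, two extensions balanced over $Z$ agree along $I_Z$. With Proposition~\ref{maximum}, this proves existence, uniqueness and the characterization by maximality. It also shows that $\hch(\F)$ is well defined for a given $Y$ and independent of $\omega$. If the weights $b$ are rational, the equations $\pdeg\Gr^i_a=0$ show that the weights $a$ are rational, and then so is $\hch(\F)$.

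Let $\rho:Y'\to Y$ be a morphism of resolutions, and $\G$ any extension on $Y$. Define $\rho^*\G$ by (C3), with arbitrary invariant filtrations along the divisors lying over the excluded set of codimension three. Then $\rho_*\ch_2(\rho^*\G)=\ch_2(\G)$.

Regard $\rho$ as a resolution of the pair $(Y,B)$. Near a general point of a centre of $\rho$, the sheaf $\G$ is a sum of parabolic line bundles. Their pullbacks have degree zero on the fibres of $\rho$. So $\rho^*\G$ is a balanced extension of $\G$. By what we have proved, $\ch_2(\G)-\rho_*\ch_2(\G')$ is effective for every extension $\G'$ of $\G$ to $Y'$.

Every extension of $\F$ to $Y'$ extends some $\G$ on $Y$, namely its reflexive direct image. Hence the two classes $\hch(\F)$, computed on $Y$ and on $Y'$, differ by the class of an effective cycle in both directions. As $X$ is K\"ahler, they are equal.
\end{proof}

For balanced $\G$ we have $(c_1(\G)\cdot E_i)_Z=\sum_{a\in[0,1)}\pdeg\Gr^i_a=0$. So over the centres, $c_1(\G)$ is Mumford's numerical pullback, and $\widehat\Delta(\F)$ is also independent of the resolution. A direct sum of balanced extensions is balanced, so $\hch$ is additive on direct sums. Proposition~\ref{upper} now gives:

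\begin{Corollary}\label{BG}
If $\F$ is semistable, then $\widehat\Delta(\F)\cdot\omega^{n-2}\ge0$. If moreover $\deg_\omega\F=0$, then $\hch(\F)\cdot\omega^{n-2}\le0$.
\end{Corollary}

\section{Kobayashi--Hitchin correspondence}\label{s5}

We use only the local part of Mochizuki's theory, which needs no projectivity.

\begin{Theorem}[{\cite[Part 2]{Mo07}}]\label{mochizuki}
Let $(H,\theta,h)$ be a tame harmonic bundle on $Y\setminus B$. The sheaves of holomorphic sections with $|s|_h=O(\prod|z_i|^{c_i-\epsilon})$ for all $\epsilon>0$ form a parabolic Higgs bundle $\cH$ on $(Y,B)$. It is locally a direct sum of parabolic line bundles. In a frame $(e_k)$ giving such a decomposition, with weights $a_{ki}$, the metric $h$ is comparable to the diagonal metric $|e_k|=\prod_i|z_i|^{a_{ki}}$ up to powers of the $|\log|z_i||$. The curvature $F_h$ is bounded with respect to $h$ and a metric of Poincar\'e type.
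\end{Theorem}

The reflexive direct image of $\cH$ is a tame parabolic Higgs sheaf on $(X,D)$. We denote it by $\F_H$. By construction $\cH$ is an extension of $\F_H$, and $h$ is adapted to $\F_H$.

\subsection{From pluriharmonic metrics to stability}

\begin{Proposition}\label{converse}
$\F_H$ is polystable, $\deg_\omega\F_H=0$ and $\hch(\F_H)\cdot\omega^{n-2}=0$.
\end{Proposition}
\begin{proof}
\emph{Polystability.} Let $S\subset\cH$ be saturated and invariant, with orthogonal projection $p$. Let $s$ be a local generator of $\det S$, and $b_i$ the sum of the weights of $S$ along $z_i=0$. Since $R(h)=0$, the Gauss--Codazzi formula shows that $\log|s|_h^2$ is psh off $B$. The trace of its complex Hessian is a positive multiple of $|\db p|^2+|[\theta,p]|^2$ where $S$ is a subbundle.

The function $\log|s|_h^2-\sum b_i\log|z_i|^2$ is at most $o(-\log|z_1\cdots z_l|)$ near $B$, so it extends as a psh function. Thus minus the parabolic first Chern class of $S$ contains a closed positive current $T$, and
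\[
\deg_\omega S=-\int_YT\wedge\alpha^{n-1}\le0.
\]
For $S=\cH$, the same function is pluriharmonic with sublogarithmic growth, so $c_1(\cH)=0$. If $\deg_\omega S=0$, then $T=0$ off $B$. So $p$ is holomorphic and commutes with $\theta$, and the harmonic bundle splits. By induction $\F_H$ is polystable of degree zero.

\emph{The second Chern number.} By Corollary~\ref{BG} and Theorem~\ref{canonical}, it suffices to prove $\ch_2(\cH)\cdot\alpha^{n-2}\ge0$. We work on the projectivized bundle, as Koll\'ar \cite{Ko} did for Hodge bundles.

Lower the weights of $\cH$ slightly to rational numbers. This gives an orbi-bundle $\cH'$ on some $Y_N$, on which $h$ is bounded. Let $\mathbb P\to Y_N$ be the bundle of lines in $\cH'$, and $\xi=c_1(\cO(1))$. Let $\kappa$ be a K\"ahler form on $Y$.

We claim that $\xi+C\kappa$ contains a smooth semipositive form, for a constant $C$ independent of the chosen rational weights. Cover $Y$ by finitely many charts with frames as in Theorem~\ref{mochizuki}. Let $h_\mu$ be the diagonal metrics with the new weights; they are smooth flat metrics on $\cH'$. The transition matrices respect the filtrations, so the ratios of the $h_\mu$ are bounded uniformly in the weights. Put $h'=\sum\vartheta_\mu^2h_\mu$, where the $\vartheta_\mu$ are smooth cut-off functions on $Y$ with $\sum\vartheta_\mu^2=1$. For a nonvanishing holomorphic section $s$, the gluing computation of \cite[Lemma 3.5]{De} gives
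\[
\sqrt{-1}\partial\db\log|s|^2_{h'}\ge\frac{2\sqrt{-1}\sum_\mu|s|_{h_\mu}^2\bigl(\vartheta_\mu\partial\db\vartheta_\mu-\partial\vartheta_\mu\wedge\db\vartheta_\mu\bigr)}{|s|^2_{h'}}\ge-C\kappa.
\]
This proves the claim.

Let $\Theta$ be the first Chern form of $\cO(1)$ for $h$, defined over $Y\setminus B$. By Theorem~\ref{mochizuki}, after increasing $C$ there is a form of Poincar\'e type
\[
T_P=C\kappa-C'\sum_i\sqrt{-1}\partial\db\log(-\log|\sigma_i|^2)
\]
with $\Theta+T_P\ge0$. Here $\sigma_i$ is the canonical section of $B_i$, and $T_P$ does not depend on $\cH'$. Relative to the semipositive form in $\xi+C\kappa$, the form $\Theta+T_P$ has a potential $\varphi$ which is bounded above. The potentials $\max(\varphi,-j)$ are bounded, so their Monge--Amp\`ere masses are cohomological. They equal $\varphi$ on any given compact set over $Y\setminus B$ once $j$ is large. Hence
\begin{equation}\label{mass}
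\int(\Theta+T_P)^{r+1}\wedge\alpha^{n-2}\le(\xi+C\kappa)^{r+1}\cdot\alpha^{n-2}.
\end{equation}

The fibre integrals of $\Theta^{r-1}$, $\Theta^r$ and $\Theta^{r+1}$ are the Segre forms $1$, $-c_1(h)$ and $\ch_2(h)+\frac12c_1(h)^2$ \cite{Mg}. The last two vanish pointwise, because $F_h=-[\theta,\theta^*]$ and $\theta\wedge\theta=0$. Also $\int T_P^2\wedge\alpha^{n-2}=C^2\kappa^2\cdot\alpha^{n-2}$, as for any form of Poincar\'e type. So \eqref{mass} becomes
\[
0\le\Bigl(\ch_2(\cH')+\tfrac12c_1(\cH')^2-(r+1)C\,c_1(\cH')\cdot\kappa\Bigr)\cdot\alpha^{n-2}.
\]
Let the weights tend to those of $\cH$. Since $c_1(\cH)=0$, we get $\ch_2(\cH)\cdot\alpha^{n-2}\ge0$.
\end{proof}

\subsection{From stability to pluriharmonic metrics}

\begin{Proposition}\label{existence}
If $\F$ is stable, $\deg_\omega\F=0$ and $\hch(\F)\cdot\omega^{n-2}=0$, then $F$ is locally free on $X^\circ$ and has an adapted pluriharmonic metric.
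\end{Proposition}
\begin{proof}
Choose the resolution so that $F$ is locally free on $U=Y\setminus B$. Let $\G$ be a balanced extension, so that $\ch_2(\G)\cdot\alpha^{n-2}=0$. Our Laplacians are $2\sqrt{-1}\Lambda\partial\db$.

\emph{Step 1: approximate solutions.} For small $\delta>0$, choose a perturbation of $\G$ in which every weight is lowered by an amount between $\delta/2$ and $\delta$. Let $K_\delta$ be its model metric from Lemma~\ref{model}. Fix one value $\delta_0$. Write $K_0$ for the corresponding metric and $\kappa_0$ for the corresponding orbifold K\"ahler form.

Choose perturbations $\G_k$ tending to $\G$. Proposition~\ref{HE} gives metrics $h_k$ with $\sqrt{-1}\Lambda_kR(h_k)=\lambda_k\id$ for K\"ahler forms $\omega_k=\alpha+\epsilon_k\kappa_k$. We take $\epsilon_k$ so small that $\omega_k\to\omega$ in $C^\infty_{\rm loc}(U)$, $\lambda_k\to0$, the volumes are bounded, and
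\begin{equation}\label{small}
\int_U|R(h_k)|^2\omega_k^n\to0,\qquad\int_U\kappa_0\wedge\omega_k^{n-1}\le C.
\end{equation}
The first condition can be achieved by \eqref{en2}. The second can be achieved because $\kappa_0$ and $\kappa_k$ are smooth on a common compact model, so their mixed integrals are finite. By Lemma~\ref{model}(3), for each $\delta$ and all large $k$ we have $h_k\le C_{k,\delta}K_\delta$ on $U$.

\emph{Step 2: a limiting harmonic bundle.} Let $\theta_a$ be a coefficient of $\theta$ in local coordinates on $U$. It is a holomorphic endomorphism commuting with $\theta$. The Bochner formula gives, as in \cite[Lemma 2.7]{Si92},
\[
\Delta_k|\theta_a|^2\ge c\,|[\theta_a,\theta_a^*]|^2\ge c'|\theta_a|^4-C,
\]
where norms are taken with $h_k$, and $C$ depends on a local bound for the eigenvalues. The maximum principle with a cut-off function bounds $|\theta|_{h_k}$ on compact subsets of $U$, uniformly in $k$.

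Therefore $\Lambda_kF_{h_k}$ is locally bounded, and $F_{h_k}$ is the sum of a locally bounded term and a term tending to zero in $L^2$. On a small ball of radius $\varrho$, the scaled energy $\varrho^{4-2n}\int|F_{h_k}|^2$ is at most $C\varrho^4+o(1)$. So Uhlenbeck's small energy compactness theorem for integrable connections with bounded $\Lambda F$ \cite[\S5]{UY} applies near every point of $U$. By elliptic regularity, a subsequence of $(F,\theta,h_k)$ converges in $C^\infty_{\rm loc}(U)$, after unitary identifications, to a Higgs bundle $(H,\theta_\infty,h_\infty)$.

By \eqref{small} the limit is a harmonic bundle. It has the same characteristic polynomial as $\theta$, so it is tame.

\emph{Step 3: a nonzero morphism.} Let $f_k$ be a positive constant times the identity, viewed as a morphism $(F,\theta,K_0)\to(F,\theta,h_k)$. Choose the constant so that $1$ is a median of $|f_k|$ on a fixed ball in $U$. The function $u_k=\log(1+|f_k|^2)$ is bounded for each $k$. The Bochner formula for morphisms of Higgs bundles (cf.\ \cite[Lemma 3.1]{Si88}) gives
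\[
\Delta_ku_k\ge-g_k,\qquad g_k=C\bigl(|\Lambda_kR(K_0)|+|\lambda_k|\bigr).
\]
The $g_k$ are locally uniformly bounded. Since $R(K_0)$ is bounded with respect to $\kappa_0$, \eqref{small} gives $\int g_k\,\omega_k^n\le C$.

The complement of $U$ is a divisor in a compact orbifold. So there are cut-off functions $\chi$ exhausting $U$ with $\int|\nabla\chi|^2\omega_k^n\to0$. Multiply the inequality by $\chi^2\bigl(1-(1+u_k)^{-1/2}\bigr)$ and integrate by parts. As $u_k$ is bounded, the term containing $\nabla\chi$ can be absorbed, and we obtain
\[
\int_U\bigl|\nabla(1+u_k)^{1/4}\bigr|^2\omega_k^n\le C\int_Ug_k\,\omega_k^n\le C.
\]
On half of the fixed ball, $u_k\le\log2$. So the Poincar\'e inequality on connected relatively compact domains bounds $(1+u_k)^{1/4}$ in $L^2_{\rm loc}(U)$. The local maximum principle for subsolutions is valid with any $L^p$ norm, $p>0$. Taking $p=\frac12$, it bounds $u_k$ on compact sets, uniformly in $k$.

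A subsequence of the $f_k$ therefore converges to a holomorphic morphism of Higgs bundles $f:F|_U\to H$. By the normalization, $f\ne0$.

\emph{Step 4: $f$ preserves the filtrations along $D$.} Work in a polydisc with coordinates $(z,t)$ around a general point of $D=\{z=0\}$. Since $\omega\le\omega_k$,
\[
\int|R(h_k)(\partial_z,\partial_{\bar z})|\,dV_{\rm Eucl}\le C\int|R(h_k)|\,\omega_k\wedge\omega^{n-1}\le C\Bigl(\int_U|R(h_k)|^2\omega_k^n\Bigr)^{1/2}\to0.
\]
After passing to a subsequence, $\mu_k=|R(h_k)(\partial_z,\partial_{\bar z})|$ tends to zero in $L^1$ on the disc $\{t=t_0\}$, for almost every $t_0$. A diagonal argument handles countably many polydiscs at once.

Fix such a disc and fix $\delta$. Put $v_k=\log(1+|f_k|^2_{K_\delta,h_k})$. The function $\mu=|R(K_\delta)(\partial_z,\partial_{\bar z})|$ is $O(|z|^{2/N-2})$ for some $N$, so it lies in $L^p$ for some $p>1$. The Bochner formula on the punctured disc gives $\partial_z\partial_{\bar z}v_k\ge-C(\mu+\mu_k)$. For large $k$ the function $v_k$ is bounded, so this holds weakly across the origin. By Step 3, $v_k$ is uniformly bounded on the boundary circle. Hence
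\[
v_k\le C+C\,G\mu+C\,G\mu_k,
\]
where $G$ is the positive Green operator of the disc. Here $G\mu$ is bounded and $G\mu_k\to0$ in $L^1$. In the limit, $|f|_{K_\delta,h_\infty}$ is bounded on the punctured disc.

Let $s$ be a local section of ${}^jF_c$. We have shown that $|f(s)|_{h_\infty}=O(|z|^{c-\delta})$ on almost every disc, for every $\delta$. Expand $f(s)$ in Laurent series in $z$, using a frame of $\cH$ as in Theorem~\ref{mochizuki}. The coefficients that would violate this bound are holomorphic in $t$ and vanish for almost every $t$, so they vanish identically. Thus $f(s)$ lies in the $c$-th member of the filtration of $\F_H$. By reflexivity, $f$ extends to a morphism $\F\to\F_H$ on $X$.

\emph{Step 5: conclusion.} The sheaf $\F$ is stable of degree zero. By Proposition~\ref{converse}, $\F_H$ is polystable of degree zero, and it has the same rank. So the nonzero morphism $f$ is an isomorphism, and $f^*h_\infty$ is an adapted pluriharmonic metric on $F|_U$.

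It remains to extend it across $X^\circ\setminus U$, which has codimension at least two in the manifold $X^\circ$. Near a point of this set the flat bundle is trivial. The squared norms of flat sections of the bundle and of its dual are psh, so they are locally bounded and have locally finite Dirichlet integral. The metric is then a bounded weakly harmonic map into the nonpositively curved space $GL_r(\mathbb C)/U(r)$, and so it is smooth \cite{HKW}. The harmonic bundle thus extends to $X^\circ$. By reflexivity its holomorphic bundle is $F|_{X^\circ}$.
\end{proof}

\subsection{Correspondence}

\begin{Theorem}\label{KH}
Theorem~\ref{B} holds. Moreover, every morphism between the parabolic Higgs sheaves of two tame harmonic bundles is parallel.
\end{Theorem}
\begin{proof}
Assume (1). By Corollary~\ref{BG}, each stable summand has $\hch\cdot\omega^{n-2}\le0$. These numbers add up to zero, so all of them vanish. Proposition~\ref{existence} gives (2).

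Assume (2). By adaptedness and reflexivity $\F=\F_H$, where $H=F|_{X^\circ}$. Proposition~\ref{converse} gives (1). Together with Lemma~\ref{tame}, this also shows that every harmonic bundle tame at general points of $D$ arises from a unique $\F$.

Let $f\ne0$ be a morphism as in the statement. Then $\log|f|^2$ is psh on $X^\circ$, and it is at most $o(-\log|z|)$ at general points of $D$. It extends to a psh function on $X$, so it is constant. The Bochner formula then gives $\nabla f=0$ and $[\theta^*,f]=0$.

Apply this to the identity of $\F$ with two adapted pluriharmonic metrics $h$ and $h'$. We find $h'=h(s\,\cdot,\cdot)$ with $s$ positive, parallel and commuting with $\theta$. The automorphism $s^{1/2}$ carries one metric to the other.
\end{proof}

The next statement also uses the theorem of Jost and Zuo \cite{JZ}: a semisimple local system on the complement of a normal crossing divisor in a compact K\"ahler manifold has a pluriharmonic metric.

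\begin{Corollary}\label{locsys}
Let $D=\emptyset$. Harmonic bundles induce an equivalence between semisimple local systems on $X_\reg$ and tame polystable reflexive Higgs sheaves on $X$ with $\deg_\omega=0$ and $\hch\cdot\omega^{n-2}=0$.
\end{Corollary}
\begin{proof}
Choose $\pi$ to be an isomorphism over $X_\reg$. Consider the category of harmonic bundles on $X_\reg$, whose morphisms are the parallel maps commuting with $\theta$. By Theorem~\ref{KH} it is equivalent to the stated category of Higgs sheaves.

A flat section $s$ of a harmonic bundle has psh $|s|^2$, which must be constant. The Bochner formula then gives $\theta s=\theta^*s=0$. So the functor from harmonic bundles to local systems is fully faithful. By \cite{JZ} its image contains all semisimple local systems.

Conversely, let $L$ be a flat subbundle of a harmonic bundle. The logarithm of the squared norm of a flat frame of $\det L$ is a multivalued psh function $u$, with periods in $H^1(X_\reg,\R)$. This group equals $H^1(Y,\R)$, because the classes $[E_i]$ are linearly independent. So there is a multivalued pluriharmonic function with the same periods. The difference is psh and single valued, hence constant. Thus $\Delta u=0$. But $\Delta u$ is a positive multiple of the squared norm of the second fundamental form of $L$. So $L^\perp$ is flat, and the local system is semisimple.
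\end{proof}

\section{Dependence on the Higgs field}\label{s6}

For a centre $Z$, define numbers $l_i$, $i\in I_Z$, by the equations
\[
\Bigl(\bigl(K_Y+B-\sum_il_iE_i\bigr)\cdot E_j\Bigr)_Z=0\qquad(j\in I_Z).
\]
These are the log discrepancies. The pair $(X,D)$ is log canonical at the general point of $Z$ if and only if all $l_i\ge0$; see \cite[\S4.1]{KM}.

Every extension of $\F$ is also an extension of $\F_0$. So Theorem~\ref{canonical} gives
\[
\hch(\F_0)-\hch(\F)=\sum_Z\tau_Z(\F)[Z],\qquad\tau_Z(\F)\ge0.
\]
Moreover, $\tau_Z(\F)=0$ if and only if $\theta$ preserves the filtrations of the balanced extension of $\F_0$ along the $E_i$, $i\in I_Z$.

\begin{Theorem}\label{lc}
If $(X,D)$ is log canonical at the general point of $Z$, then $\tau_Z(\F)=0$ for every tame $\F$. Otherwise $\tau_Z(\F)>0$ for $\F=\cO_X\oplus\Omega_X^{[1]}(\log D)$, with zero weights and the tautological Higgs field. In particular Theorem~\ref{C} holds.
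\end{Theorem}
\begin{proof}
The tautological Higgs field maps the second summand identically to $\cO_X\otimes\Omega^{[1]}_X(\log D)$. It is nilpotent, hence tame. Let $\cW_0$ be the balanced extension of $\Omega^{[1]}_X(\log D)$ with zero Higgs field. If $\tau_Z=0$, then $\theta$ is logarithmic on $\cO_Y\oplus\cW_0$. This means $\cW_0\subset\Omega^1_Y(\log B)$ along $I_Z$. Over the general point of $Z$, the determinant of $\cW_0$ is $K_Y+B-\sum l_iE_i$. So all $l_i\ge0$. This proves the second assertion.

Now assume that all $l_i\ge0$. Let $\G$ be the balanced extension of $\F_0$. Near a smooth point of $Z$, choose holomorphic functions $t_1,\dots,t_{n-2}$ on $X$ that restrict to coordinates on $Z$. For very general $z\in Z$, let $S$ be the fibre of $t\circ\pi$ containing $\pi^{-1}(z)$, taken as a germ along that curve. It is a smooth surface transverse to $B$, and $\G$ is a parabolic bundle near it.

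The restriction $\G|_S$ is balanced. Otherwise the maximal destabilizing subbundles on very general fibres of some $E_i\to Z$ would glue to a destabilizing subsheaf of some $\Gr^i_a$. This is the construction of the relative Harder--Narasimhan filtration \cite[\S2.3]{HL}. It applies with parabolic degrees, and with relative Douady spaces of the projective morphism $E_i\to Z$ in place of Quot schemes.

Run the minimal model program for $K_S+B|_S$, contracting only exceptional curves. Since $l_i\ge0$, it ends with a contraction $\nu:S\to S_1$ onto a dlt pair $(S_1,B_1)$ such that $K_{S_1}+B_1$ has degree zero on the remaining exceptional curves. The boundary is reduced, so $(S_1,B_1)$ is locally the quotient of a normal crossing pair by a finite group acting freely in codimension one \cite[\S4.1]{KM}. Let $\Omega_1$ be its orbifold logarithmic cotangent bundle.

On each exceptional curve of $S_1$, the residue sequence presents $\Omega_1$ as an extension of two orbifold line bundles of degree zero. On the curves contracted by $\nu$, its pullback is flat with finite monodromy. So $\nu^*\Omega_1$ is a balanced parabolic bundle on $S$. Logarithmic forms pull back to logarithmic forms, so $\nu^*\Omega_1\subset\Omega^1_S(\log B|_S)$.

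Let $\cW$ be the preimage of $\nu^*\Omega_1$ in $\Omega_Y^1(\log B)|_S$. It is an extension of $\nu^*\Omega_1$ by the trivial bundle spanned by the $dt_k$, so it is balanced. Tensor products of semistable parabolic bundles on a curve are semistable. Hence $\G|_S\otimes\cW$ is balanced.

Off the exceptional curve, $\theta$ is a morphism of parabolic bundles $\G|_S\to\G|_S\otimes\cW$. The proof of Lemma~\ref{maxprinciple}, applied on $S$ with zero Higgs fields, shows that it is a morphism on all of $S$. Since $\cW\subset\Omega^1_Y(\log B)|_S$ and $z$ is very general, $\theta$ is logarithmic on $\G$ along the $E_i$, $i\in I_Z$. Thus $\tau_Z(\F)=0$.
\end{proof}

\begin{Remark}\label{klt}
Suppose that $D=\emptyset$ and that $X$ has quotient singularities in codimension two, as klt spaces do. Outside codimension three, $F$ is then an orbi-bundle. Its pullback to $Y_N$, for $N$ sufficiently divisible, is flat with finite monodromy on the fibres of $\pi$. By uniqueness on the surfaces $S$ above, it is the balanced extension. So $\hch(\F)$ is the orbifold second Chern character used in \cite{GKPT,ZZZ}.

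In Example~\ref{cone}, the pullback of $K_C^{1/2}\oplus K_C^{-1/2}$ to the blow-up of the vertex is balanced as a Higgs bundle. So $\hch(\F)=0$, while $\tau_Z(\F)=(g-1)^2/d$ at the vertex.
\end{Remark}

\end{document}
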